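\documentclass[11pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}
\newtheorem{example}[lemma]{Example}

\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matC}{\mathbb{C}}
\newcommand{\matF}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}

\title{Fox colorings, ribbon knots, \\ and the Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Jones polynomial, taken alone, can prove that an algebraically slice knot in $S^3$ is not ribbon. If $K$ is ribbon and $V_K(e^{i\pi/3})=-3$, then $9$ divides $V_K'(-1)$. This condition fails for some knot that has the Seifert matrix of a ribbon knot.

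We also bound the ribbon genus of a knot in $S^3$ from below, in terms of a signature, a nullity, and the multiplicity of $-1$ as a root of $V_K$ modulo a prime. The bound is sharp and unbounded on algebraically slice knots. Both results come from an expansion of the Jones polynomial at $t=-1$, in which an obstruction to extending Fox colorings over surfaces in the four-ball appears.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The Alexander polynomial of a ribbon knot is strongly constrained by the Fox--Milnor condition \cite{FM}, and it is natural to look for constraints on its Jones polynomial $V_K(t)$. For ribbon \emph{links} there is one: Eisermann \cite{Eis} proved that the Jones polynomial has a zero of the largest possible order at $t=-1$. Carrega and Martelli \cite{CM} turned this into a lower bound for the ribbon genus of knots in $\#_g(S^2\times S^1)$. Neither result gives information on knots in $S^3$, because $V_K(-1)$ is odd and hence never zero. The first open problem discussed in \cite[Section 7]{CM} is to find a way around this.

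In this paper we obtain a ribbon obstruction and a lower bound for the ribbon genus of knots in $S^3$. We stay at the point $t=-1$, but we reduce the polynomial modulo an odd number.

\subsection{Ribbon knots}
A few values of $V_K$ are determined by a Seifert matrix, and they give some well-known restrictions. If $K$ is slice then $V_K(-1)$ is a square, and consequently $V_K(i)=1$ and $V_K(e^{i\pi/3})\neq -1$, see \cite{Eis} and \cite[Proposition 9.1]{AK}. Every algebraically slice knot satisfies these conditions. As far as we know, the following is the first restriction on the Jones polynomial of a ribbon knot that goes further.

\begin{teo} \label{nine:teo}
Let $K\subset S^3$ be a ribbon knot. If $V_K(e^{i\pi/3})=-3$, then
$$V_K'(-1)\equiv 0 \pmod 9.$$
\end{teo}

\begin{teo} \label{nine:example:teo}
There is a knot $K$ that has the same Seifert matrix as the ribbon knot $8_{20}\#8_{20}$, and such that
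$$V_K(e^{i\pi/3})=-3, \qquad V_K'(-1)\not\equiv 0 \pmod 9.$$
In particular, no ribbon knot has the same Jones polynomial as $K$.
\end{teo}

The value at $e^{i\pi/3}$ is used only to get information on the $3$-primary part of the linking form of the double branched cover $\Sigma_K$. If we are given the linking form, any odd prime will do.

\begin{teo} \label{linking:teo}
Let $K$ be a ribbon knot and $p$ an odd prime. Suppose that the $p$-primary part of the linking form of $\Sigma_K$ is
$$\big\langle \alpha/p^k\big\rangle\oplus\big\langle \beta/p^l\big\rangle$$
where $k,l\geqslant 1$ and $-\alpha\beta$ is not a square modulo $p$. Then $V_K'(-1)$ is divisible by $p$, and by $9$ if $p=3$.
\end{teo}

The number $V_K'(-1)$ was related by Mullins \cite{Mu} to the Casson--Walker invariant of $\Sigma_K$. Mizuma \cite{Miz} used it to estimate the ribbon number of knots that are known to be ribbon.

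\subsection{Ribbon genus}
For an odd prime $p$ and a link $L\subset S^3$, we denote by
$$m_p(L)$$
the multiplicity of $t=-1$ as a root of $V_L$ modulo $p$. If the number of components is even, we first multiply $V_L$ by $t^{1/2}$. The multiplicity is finite because $V_L(1)$ is a power of $-2$.

The \emph{ribbon genus} $g_r(K)$ is the least genus of an orientable surface in $D^4$ without local maxima that is bounded by $K$. Given a Seifert matrix $A$ for $K$, let $\sigma_\omega(K)$ and $\eta_\omega(K)$ be the signature and the nullity of $(1-\omega)A+(1-\bar\omega)A^T$.

\begin{teo} \label{genus:teo}
Let $p$ be an odd prime and $\omega$ a primitive $(2p)^{\rm th}$ root of unity. For every knot $K\subset S^3$ we have
$$2g_r(K)\geqslant |\sigma_\omega(K)|+\eta_\omega(K)-3\,m_p(K).$$
\end{teo}

The order of $\omega$ is not a prime power, so $\sigma_\omega$ and $\eta_\omega$ can be large on a ribbon knot, see for instance \cite{ChL}. The theorem says that this must be compensated by a zero of the Jones polynomial modulo $p$. It can determine the ribbon genus in cases where the Seifert matrix gives no lower bound at all.

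\begin{teo} \label{sharp:teo}
Let $p\geqslant 5$ be prime. For every $g\geqslant 1$ there is a knot $K$ with the Seifert matrix of a ribbon knot, such that
$$|\sigma_\omega(K)|=\eta_\omega(K)=4g, \qquad m_p(K)=2g, \qquad g_r(K)=g.$$
The inequality of Theorem \ref{genus:teo} is an equality for $K$.
\end{teo}

\begin{rem}
We use only one property of a ribbon surface $S$: it is \emph{homotopically ribbon}, that is $\pi_1(S^3\setminus \partial S)\to\pi_1(D^4\setminus S)$ is onto. Our proofs do not apply to arbitrary surfaces, and we do not know whether the knots in Theorems \ref{nine:example:teo} and \ref{sharp:teo} are slice. In this respect the closest earlier result is the ribbon obstruction of Park and Powell \cite{PP}. It lives in the third homology of a metabelian group, and exploits surjectivity in a similar way.
\end{rem}

\subsection{Colorings and surfaces}
The link between the Jones polynomial and the four-ball is provided by Fox colorings. Let $S\subset D^4$ be a surface bounded by $L$. Consider the Fox $p$-colorings of $L$ that extend over $S$, modulo the constant ones, and let $h_p(S)$ be the dimension of this vector space.

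\begin{teo} \label{main:teo}
Let $S\subset D^4$ be a smooth properly embedded surface without closed components, and $L=\partial S$. For every odd prime $p$ we have
$$m_p(L)\geqslant \tfrac 23\, h_p(S).$$
\end{teo}

Here $S$ may be non-ribbon, disconnected, and non-orientable, and its Euler characteristic plays no role. The general problem of extending a quotient of a knot group over some surface is studied by Kjuchukova and Orr \cite{KjO} with different methods.

\subsection{Proofs}
The Alexander polynomial is a determinant, and hence a Gaussian integral in anticommuting variables \cite{KS}. The Jones polynomial is the same kind of integral, with an additional quartic term that is divisible by $t+1$. Modulo $p$ and at $t=-1$, each independent coloring gives two null directions of the quadratic term. Only monomials divisible by $t+1$ can supply the corresponding variables, and each supplies at most four of them.

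We show that the restriction of the quartic term to the null directions is a quandle cocycle invariant. It vanishes on the colorings that extend over $S$. For these colorings each factor $t+1$ then supplies at most \emph{three} variables, and this gives the ratio $\frac 23$. The count is similar in spirit to the estimates of Cochran and Melvin \cite{CoM} for the quantum invariants of $3$-manifolds.

It remains to force many colorings to extend. This is done by classical arguments, and it is the only place where we need $S$ to be ribbon.

\subsection{Structure of the paper}
The cocycle invariant is defined in Section \ref{colorings:section}, and the integral formula is derived in Section \ref{integral:section}. We combine them in Section \ref{estimates:section} to get Theorem \ref{main:teo}. Section \ref{ribbon:section} contains the proofs of Theorems \ref{nine:teo}, \ref{linking:teo} and \ref{genus:teo}. The examples are built in Section \ref{examples:section}, and we end with some questions in Section \ref{questions:section}.

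\section{Colorings and weights} \label{colorings:section}
We define an invariant of colored links that vanishes when the coloring extends over a surface. All surfaces are smooth, compact, properly embedded in $D^4$, and without closed components.

\subsection{Fox colorings}
For an element $x$ of an abelian group $U$, let $s_x$ be the reflection $s_x(u)=2x-u$. We color diagrams with finite groups $U$ of odd order.

Let $D\subset \matR^2$ be a diagram of a link $L$. A \emph{$U$-coloring} assigns an element of $U$ to each arc, so that a strand colored $x$ gets the color $s_yx$ when it passes under an arc colored $y$. We also color the regions: the unbounded region has color $0$, and we apply $s_x$ each time we cross an arc colored $x$. This is consistent around a crossing because $s_{s_yx}=s_ys_xs_y$.

By the Wirtinger presentation, a coloring is the same as a homomorphism from $\pi_1(S^3\setminus L)$ to the group of maps $u\mapsto \pm u+c$ that sends meridians to reflections. The coloring \emph{extends over} a surface $S$ with $\partial S=L$ if this homomorphism extends to $\pi_1(D^4\setminus S)$. An $\matF_p^h$-coloring is a list of $h$ colorings in $\matF_p$, and it extends if and only if each of them does.

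Let $\matF_p^-$ be the local system on which the meridians act by $-1$. The $\matF_p$-colorings correspond to crossed homomorphisms with values in $\matF_p^-$, and the constant colorings to the principal ones. So $h_p(S)$ is the rank of the restriction map
\begin{equation} \label{restriction:eqn}
H^1(D^4\setminus S;\matF_p^-)\longrightarrow H^1(S^3\setminus L;\matF_p^-).
\end{equation}
Let $W$ and $\Sigma_L$ be the double covers of $D^4$ and $S^3$ branched along $S$ and $L$. Since $p$ is odd, the map (\ref{restriction:eqn}) is identified with $H^1(W;\matF_p)\to H^1(\Sigma_L;\matF_p)$. More generally, the $U$-colorings modulo the constant ones form the group $\Hom(H_1(\Sigma_L),U)$.

\subsection{Weights}
The following is a special case of the notion of shadow cocycle for a quandle \cite{CJKLS, CKS}, in the unoriented form of \cite{KO}.

\begin{defn}
A \emph{weight} is a function $\varphi$ from $U^3$ to some abelian group such that
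\begin{gather}
\varphi(r,x,x)=0, \label{W1:eqn} \\
\varphi(s_xr,x,y)=-\varphi(r,x,y)=\varphi(s_yr,s_yx,y), \label{W2:eqn}
\end{gather}
and
\begin{multline} \label{W3:eqn}
\varphi(r,x,y)+\varphi(s_yr,s_yx,z)+\varphi(r,y,z) \\
=\varphi(s_xr,y,z)+\varphi(r,x,z)+\varphi(s_zr,s_zx,s_zy).
\end{multline}
\end{defn}

A crossing has four corners. Two of them are swept by the over-strand when it rotates counterclockwise: we call these \emph{positive}, and the other two \emph{negative}. Pick a corner, and let $r,x,y$ be the colors of its region, its under-arc, and its over-arc. The \emph{contribution} of the crossing is $\pm\varphi(r,x,y)$, with the sign of the corner. By (\ref{W2:eqn}) it does not depend on the corner. We write $\varphi(D)$ for the sum of the contributions of all crossings of the colored diagram $D$.

\begin{prop} \label{cobordism:prop}
The sum $\varphi(D)$ is invariant under Reidemeister moves. If the coloring extends over some surface, then $\varphi(D)=0$.
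\end{prop}
\begin{proof}
A Reidemeister move does not alter the colors of arcs and regions outside the disc where it takes place. The crossing in a first move contributes zero by (\ref{W1:eqn}). In a second move, the two corners of the bigon have equal colors and opposite signs. For the third move, take three vertical strands colored $x,y,z$ at the bottom, with a region colored $r$ on their left, and let the strand coming from the bottom right pass over at every crossing. If we use the left corners, the two sides of the braid relation contribute the two sides of (\ref{W3:eqn}). The mirror version of the third move follows from this one and the second move.

Suppose that the coloring extends over $S$. We put $S$ in general position in $\matR^3\times[0,1)$, and get a movie of diagrams from $D$ to the empty one. The homomorphism defined on $\pi_1(D^4\setminus S)$ sends all meridians of $S$ to reflections, so it colors every frame. Consecutive frames differ in a disc, by a Reidemeister move, a birth, a death, or a saddle, and their colors agree outside the disc. The last three moves involve no crossing. Hence $\varphi(D)=\varphi(\emptyset)=0$.
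\end{proof}

\subsection{The area weight}
We are interested in the function
$$\theta(r,x,y)=\big((x-r)\wedge(y-r)\big)\otimes(x\wedge y)\ \in\ \Lambda^2U\otimes\Lambda^2U.$$
Polynomial cocycles of a similar kind were found by Mochizuki \cite{Mo} and Nosaka \cite{No}.

\begin{lemma} \label{area:lemma}
The function $\theta$ is a weight, for every abelian group $U$.
\end{lemma}
\begin{proof}
Condition (\ref{W1:eqn}) is clear. Replacing $r$ with $s_xr$ changes the sign of the first factor only. Applying $s_y$ to $r$ and $x$ changes the sign of the second factor only. This gives (\ref{W2:eqn}). Now write
$$\theta(r,x,y)=\alpha\otimes a,\qquad \theta(r,x,z)=\beta\otimes b,\qquad \theta(r,y,z)=\gamma\otimes c$$
with the factors given by the definition. The other three terms of (\ref{W3:eqn}) are
\begin{align*}
\theta(s_yr,s_yx,z)&=(2\alpha-\beta)\otimes(2c-b),\\
\theta(s_xr,y,z)&=(2\alpha-2\beta+\gamma)\otimes c,\\
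\theta(s_zr,s_zx,s_zy)&=\alpha\otimes(a-2b+2c).
\end{align*}
Both sides of (\ref{W3:eqn}) equal $\alpha\otimes(a-2b+4c)+\beta\otimes(b-2c)+\gamma\otimes c$.
\end{proof}

Consider a crossing of sign $\varepsilon=\pm1$ whose strands are both oriented upwards. Let $x,y$ be the colors at its bottom left and bottom right, and $r$ the color of the region on its left. The bottom corner has sign $\varepsilon$ and color $s_xr$, and $\theta$ is symmetric in its last two arguments. The contribution of the crossing is therefore
\begin{equation} \label{upward:eqn}
-\varepsilon\,\theta(r,x,y).
\end{equation}

\subsection{The prime three}
When $U=(\matZ/9)^2$ the area weight takes values in $\Lambda^2U\otimes\Lambda^2U=\matZ/9$. In this case it vanishes under a weaker hypothesis.

\begin{prop} \label{three:prop}
Let $D$ be colored in $(\matZ/9)^2$. If the reduction of the coloring modulo $3$ extends over some surface, then $\theta(D)=0$ in $\matZ/9$.
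\end{prop}
\begin{proof}
Set $u=y-x$ and $w=r-x$, and denote the two coordinates by subscripts. We have $\theta=-(w_1u_2-w_2u_1)(y_1u_2-y_2u_1)$, that is $\theta=3\tau-\kappa$ where
$$\tau=u_1u_2(y_1w_2+y_2w_1),\qquad \kappa=u_2^2y_1w_1+u_1^2y_2w_2+2\tau.$$
These integer polynomials are linear in $w$ and quadratic in $u$, so they satisfy (\ref{W1:eqn}) and (\ref{W2:eqn}).

We show that the contributions of $\kappa$ telescope. Define
$$\ell(x,w)=x_1x_2^2w_1+x_1^2x_2w_2.$$
Orient the diagram and cut it into edges at the crossings. Label each edge with $\ell(x,r-x)$, where $x$ is its color and $r$ is the color of the region on its left. Consider a negative crossing as in (\ref{upward:eqn}). Its left corner is positive, with colors $r,x,y$. The labels of the entering edges minus those of the leaving edges give
\begin{multline*}
\ell(x,w)+\ell(y,2x-r-y)-\ell(y,r-y)-\ell(2y-x,-w)\\
=\ell(y-u,w)-2\ell(y,w)+\ell(y+u,w)=2\kappa(r,x,y).
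\end{multline*}
This is twice the contribution of the crossing. The same holds at a positive crossing, since a reflection in a horizontal line exchanges the entering and leaving edges and reverses the signs of the corners.

Summing over all crossings we get $\kappa(D)=0$. The computation also shows that $\kappa$ satisfies (\ref{W3:eqn}) over $\matZ$: twice either side is the sum of the three bottom labels minus the sum of the three top ones. By Lemma \ref{area:lemma} the polynomial $\tau=(\theta+\kappa)/3$ satisfies (\ref{W3:eqn}) too. Its reduction modulo $3$ is therefore a weight for $\matF_3^2$, and Proposition \ref{cobordism:prop} gives $\tau(D)\equiv 0 \pmod 3$. Hence $\theta(D)=3\tau(D)=0$.
\end{proof}

\section{The Jones polynomial as an integral} \label{integral:section}
We recall a state sum for the Jones polynomial and rewrite it with anticommuting variables.

\subsection{The state sum}
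Let $D$ be the closure of a braid with $n$ strands and writhe $w$. The braid is oriented upwards and is closed on its right. We mark one point on each closing arc, and call the outermost marked point the \emph{base point}. The crossings and the marked points are the \emph{vertices} of $D$, and they cut $D$ into \emph{edges}. At a crossing $c$, of sign $\varepsilon_c$, we denote by $c_1,c_2$ the entering edges and by $c_1',c_2'$ the leaving ones, from left to right. Let
$$B=\begin{pmatrix} 1-t & t\\ 1&0\end{pmatrix}$$
be the Burau matrix.

A \emph{state} is a set of edges, called \emph{occupied}, such that at every vertex as many occupied edges enter as leave. It assigns a factor to each vertex:
\begin{itemize}
\item a vertex with no occupied edge, or with four, has factor $1$;
\item a crossing $c$ where only $c_j$ and $c_i'$ are occupied has factor $(B^{\varepsilon_c})_{ij}$;
\item an occupied marked point has factor $t$, unless it is the base point, which has factor $0$.
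\end{itemize}
Let $Z(t)$ be the sum over all states of the product of these factors. We have
\begin{equation} \label{Jones:eqn}
V_L(t)=\pm\, t^{(w-n+1)/2}\,Z(t).
\end{equation}
This is the usual $R$-matrix formula for the Jones polynomial \cite{Jo, Tu}, with the first strand cut open; see also \cite{LW}. For instance, the positive trefoil on two strands has $Z=1+t^2-t^3$.

\subsection{Anticommuting variables}
Consider the exterior algebra, over a commutative ring, with two generators $\bar\psi_e,\psi_e$ for each edge $e$. The \emph{integral} $\int a$ of an element $a$ is the coefficient of $\prod_e\bar\psi_e\psi_e$ in $a$. An invertible linear change of the generators multiplies all integrals by the same unit.

If $a=\sum_j a_j$ is a sum of monomials of positive even degree, we set
$$\exp a=\prod_j(1+a_j).$$
Over $\matQ$ this is the usual exponential. It follows that over any ring $\exp$ is well defined, turns sums into products, and commutes with linear changes of the generators. Indeed these properties are polynomial identities over $\matZ$ in the coefficients.

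We define a matrix $T$ whose rows and columns are indexed by the edges. At a crossing we set $T_{c_i'c_j}=(B^{\varepsilon_c})_{ij}$. If $f$ enters and $e$ leaves a marked point other than the base point, we set $T_{ef}=-t$. All other entries are zero. Let $M=I-T$ and
$$\Phi=\sum_{e,f}\bar\psi_eM_{ef}\psi_f+\sum_c(1+t^{\varepsilon_c})\,\bar\psi_{c_1'}\psi_{c_1}\bar\psi_{c_2'}\psi_{c_2}.$$

\begin{prop} \label{integral:prop}
We have $Z=\int\exp\Phi$.
\end{prop}
\begin{proof}
The element $\exp\Phi$ is a product. It has a factor $1+\bar\psi_e\psi_e$ for each edge, and a factor $1-T_{ef}\bar\psi_e\psi_f$ for each marked point. Since $\det B^{\varepsilon}+(1+t^\varepsilon)=1$, the factor of a crossing $c$ is
$$1-\sum_{i,j}(B^{\varepsilon_c})_{ij}\,\bar\psi_{c_i'}\psi_{c_j}+\big(-\bar\psi_{c_1'}\psi_{c_1}\big)\big(-\bar\psi_{c_2'}\psi_{c_2}\big).$$
Expand the product. In a term of top degree, the generators $\bar\psi_e$ and $\psi_e$ come either both from the factor of $e$, or both from the factors of its endpoints. In the second case we declare $e$ occupied. So the terms of top degree correspond to the states.

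At a crossing with four occupied edges, join $c_1$ to $c_1'$ and $c_2$ to $c_2'$. The occupied edges then form disjoint simple closed curves. For each curve, the product of the elements $-\bar\psi_e\psi_f$ over its pairs of consecutive edges equals $-\prod\bar\psi_e\psi_e$. Moreover the curve winds once around the braid axis, so it contains exactly one marked point. Its sign $-1$ thus turns the entry $-t$ of that point into $t$, and the term gives the product of the factors of the state.
\end{proof}

\subsection{Null vectors}
Let $R=\matZ/N$ with $N$ odd. An $R$-coloring of $D$ is \emph{based} if the base point has color $0$. We consider it as a column vector $x=(x_e)$, and we associate to it the row vector
$$x^*_e=x_e-r_e$$
where $r_e$ is the color of the region on the left of $e$. Let $M_0$ be the matrix $M$ at $t=-1$.

\begin{lemma} \label{null:lemma}
The solutions of $M_0x=0$ are exactly the based colorings. The map $x\mapsto x^*$ is linear and injective on them, and $x^*M_0=0$.
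\end{lemma}
\begin{proof}
At $t=-1$ we have $B=\left(\begin{smallmatrix}2&-1\\1&0\end{smallmatrix}\right)$. The equation $M_0x=0$ says that $x$ obeys the coloring rule at the crossings, does not change at the marked points other than the base point, and vanishes on the edge leaving the base point. The alternating sum of the colors along a horizontal line is the same at all levels of the braid. Hence $x$ also vanishes on the edge entering the base point. This proves the first assertion.

If $x^*=0$, each edge has the same color as the region on its left, and hence as the one on its right. All colors are then zero, so the map is injective.

The vector $x^*$ vanishes next to the base point and does not change at the marked points. At a positive crossing, with the notation of (\ref{upward:eqn}), its values on the entering and on the leaving edges are respectively
$$(x-r,\ y-2x+r)\qquad\text{and}\qquad(2x-y-r,\ 2y-3x+r).$$
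The first pair is the second one multiplied on the right by $B$. A negative crossing is the same picture upside down. Therefore $x^*=x^*T$ at $t=-1$.
\end{proof}

The same formulas hold for colorings in $U=R^h$. Since $\det B=1$ at $t=-1$, they give at every crossing
\begin{equation} \label{star:eqn}
x^*_{c_1'}\wedge x^*_{c_2'}=x^*_{c_1}\wedge x^*_{c_2}=(x_{c_1}-r)\wedge(x_{c_2}-r)
\end{equation}
where $r$ is the color of the region on the left of $c$.

\section{Estimates at $t=-1$} \label{estimates:section}
We now locate the area weight inside $\Phi$ and prove Theorem \ref{main:teo}. In this section the ring $R$ is either $\matF_p$ or $\matZ/9$, and in the second case we set $p=3$. We work over $R[[z]]$ with $z=t+1$.

\subsection{Special variables}
Let $x^1,\ldots,x^h$ be based $R$-colorings of the closed braid $D$ that are linearly independent modulo $p$. Together they form a coloring in $U=R^h$, and $\theta(D)$ will refer to this coloring.

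By Lemma \ref{null:lemma} the vectors $x^{j*}$ are also independent modulo $p$. We complete the $x^j$ to a basis of the column vectors, and the $x^{j*}$ to a basis of the row vectors. This gives an invertible change of generators
$$\psi_e=\sum_{j=1}^hx^j_e\,\xi_j+\ldots,\qquad \bar\psi_e=\sum_{j=1}^hx^{j*}_e\,\bar\xi_j+\ldots$$
with coefficients in $R$, where the dots involve only the $\xi_j$ or the $\bar\xi_j$ with $j>h$. We call the $2h$ variables $\xi_j,\bar\xi_j$ with $j\leqslant h$ \emph{special}. If $v_1,\ldots,v_h$ is the standard basis of $U$, we identify $(v_i\wedge v_j)\otimes(v_k\wedge v_l)$ with $\bar\xi_i\bar\xi_j\xi_k\xi_l$.

\begin{lemma} \label{shape:lemma}
We have $\Phi=\Phi_0+z\Phi_1$, where:
\begin{enumerate}
\item $\Phi_0$ is a bilinear form over $R$ that involves no special variable;
\item the monomials of $\Phi_1$ have degree two or four;
\item the sum of the monomials of $\Phi_1$ with four special variables equals $\theta(D)$ modulo $z$.
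\end{enumerate}
\end{lemma}
\begin{proof}
We have $1+t^{\varepsilon}\equiv\varepsilon z$ modulo $z^2$. Hence the value $\Phi_0$ of $\Phi$ at $z=0$ is the bilinear form with matrix $M_0$, and (1) follows from Lemma \ref{null:lemma}. Assertion (2) is obvious. The quartic part of $\Phi_1$ is, modulo $z$,
$$-\sum_c\varepsilon_c\,\bar\psi_{c_1'}\bar\psi_{c_2'}\psi_{c_1}\psi_{c_2}.$$
If we keep only the special variables, it becomes
$$-\sum_c\varepsilon_c\,\big(x^*_{c_1'}\wedge x^*_{c_2'}\big)\otimes\big(x_{c_1}\wedge x_{c_2}\big).$$
This equals $\theta(D)$ by (\ref{star:eqn}) and (\ref{upward:eqn}).
\end{proof}

\subsection{The lower bound}
It only remains to count.

\begin{proof}[Proof of Theorem \ref{main:teo}]
Represent $L$ as a closed braid $D$, and take $R=\matF_p$. Let $x^1,\ldots,x^h$ be a basis for the based colorings that extend over $S$, so that $h=h_p(S)$. Proposition \ref{cobordism:prop} gives $\theta(D)=0$.

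Consider a monomial of $\Phi$ that contains $j$ special variables. By Lemma \ref{shape:lemma}, its coefficient is divisible by $z$ if $1\leqslant j\leqslant 3$, and by $z^2$ if $j=4$. In all cases it vanishes to order at least $j/3$ at $z=0$. A term of top degree in $\exp\Phi$ is a product of such monomials that contains all the $2h$ special variables. So it vanishes to order at least $2h/3$. We conclude by Proposition \ref{integral:prop} and (\ref{Jones:eqn}).
\end{proof}

\subsection{The leading coefficient}
When we use all the colorings, the same count computes one coefficient of $V_L$.

\begin{prop} \label{leading:prop}
Suppose that $h=2s$, and that $x^1,\ldots,x^h$ reduce to a basis of the based $\matF_p$-colorings. Let $\Theta\in R$ be the coefficient of $\bar\xi_1\cdots\bar\xi_h\,\xi_1\cdots\xi_h$ in $\exp\theta(D)$. There is a unit $\lambda\in R$ such that
$$Z\equiv\lambda\,\Theta\, z^s \pmod{z^{s+1}}.$$
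\end{prop}
\begin{proof}
Each monomial of $z\Phi_1$ contains at most four of the $4s$ special variables. A term of top degree in $\exp\Phi_0\cdot\exp(z\Phi_1)$ therefore uses at least $s$ such monomials. If it uses exactly $s$, each of them has four special variables. Hence
$$\int\exp\Phi\equiv z^s\int\exp\Phi_0\cdot\exp\theta(D) \pmod{z^{s+1}}.$$
Up to a unit, the last integral is $\Theta$ times the determinant of $\Phi_0$ as a form in the non-special variables. This determinant is a unit, because $M_0$ has corank exactly $h$ modulo $p$.
\end{proof}

\begin{cor} \label{derivative:cor}
Let $K$ be a knot, and let $x^1,x^2$ be based $R$-colorings that reduce to a basis of the based $\matF_p$-colorings. Then $V_K'(-1)$ is a unit times $\theta(D)$ in $R$.
\end{cor}

\begin{example}
The closure of $(\sigma_1\sigma_2)^6$ has $Z=1+t^2+2t^7=12z+\ldots$ If we color its strands with $0,v_1,v_2$, the twelve crossings contribute
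$$0,\ 0,\ -1,\ 0,\ -4,\ -1,\ -4,\ 0,\ -1,\ 0,\ 0,\ -1.$$
So $\Theta=-12$, in agreement with Proposition \ref{leading:prop}.
\end{example}

\section{Ribbon surfaces} \label{ribbon:section}
We describe two situations in which many colorings must extend over a ribbon surface, and deduce our obstructions.

\subsection{Signature and nullity}
Let $\omega$ be a primitive $(2p)^{\rm th}$ root of unity. Its minimal polynomial takes the value $p$ at $-1$, so there is a ring homomorphism $\matZ[\omega]\to\matF_p$ that sends $\omega$ to $-1$. The following is a variation on the Murasugi--Tristram inequality.

\begin{lemma} \label{signature:lemma}
If a knot $K$ bounds an orientable homotopically ribbon surface $S$ of genus $g$, then
$$|\sigma_\omega(K)|+\eta_\omega(K)\leqslant 2g+2h_p(S).$$
\end{lemma}
\begin{proof}
Let $X$ be the exterior of $S$. We use homology with coefficients in $\matC$, twisted so that the meridian acts by $\omega$. The intersection form on $H_2(X)$ has signature $\pm\sigma_\omega(K)$, see \cite{Vi}.

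The boundary $\partial X$ is the union of the exterior of $K$ and of $S\times S^1$. The second piece and its boundary torus are acyclic, so $\dim H_1(\partial X)=\eta_\omega(K)$. Both $H_0(X)$ and $H_0(\partial X)$ vanish. By hypothesis $H_1(\partial X)\to H_1(X)$ is onto, so $H_1(X,\partial X)=0$ and by duality $H_3(X)=0$.

Set $d=\dim H_1(X)$. Since $\chi(X)=2g$, the spaces $H_2(X)$ and $H_2(X,\partial X)$ have dimension $2g+d$. The exact sequence
$$H_2(X)\longrightarrow H_2(X,\partial X)\longrightarrow H_1(\partial X)\longrightarrow H_1(X)\longrightarrow 0$$
shows that the intersection form has rank $2g+2d-\eta_\omega(K)$. This number is therefore at least $|\sigma_\omega(K)|$.

The twisted cellular chain complex of $X$ is defined over $\matZ[\omega]$, and the ranks of its differentials cannot increase when we map to $\matF_p$. So $d\leqslant\dim H_1(X;\matF_p^-)$. The latter dimension equals $h_p(S)$, because the map (\ref{restriction:eqn}) is injective when $S$ is homotopically ribbon.
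\end{proof}

\begin{proof}[Proof of Theorem \ref{genus:teo}]
Apply the lemma to a ribbon surface $S$ of minimal genus. Theorem \ref{main:teo} gives $2h_p(S)\leqslant 3m_p(K)$.
\end{proof}

\subsection{Linking forms}
For a disc, the linking form may be enough to force all colorings to extend.

\begin{proof}[Proof of Theorem \ref{linking:teo}]
Let $S$ be a homotopically ribbon disc for $K$, and $W$ the double cover of $D^4$ branched along $S$. Let $H=\matZ/p^k\oplus\matZ/p^l$ be the $p$-primary part of $H_1(\Sigma_K)$, and $P\subset H$ the kernel of the map to $H_1(W)$. The manifold $W$ is a rational homology ball, so $P$ is isotropic and $|P|^2=|H|$, see \cite{CG}. Since $S$ is homotopically ribbon, $H_1(\Sigma_K)\to H_1(W)$ is onto. The $p$-primary part of $H_1(W)$ is hence $H/P$.

Let $(m,n)\in P$. The number
$$\frac{\alpha m^2}{p^k}+\frac{\beta n^2}{p^l}$$
is an integer. If its two terms were not integers, they would have the same negative $p$-adic valuation. We would then get $\alpha m_0^2+\beta n_0^2\equiv0\pmod p$ for some $m_0,n_0$ prime to $p$, against the hypothesis on $-\alpha\beta$. Therefore $p^k\mid m^2$ and $p^l\mid n^2$. This shows that $P\subset pH$ and that $|P|\leqslant p^{\lfloor k/2\rfloor+\lfloor l/2\rfloor}$. In particular $k$ and $l$ are even.

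Every homomorphism $H\to\matF_p$ vanishes on $P$, and so factors through $H_1(W)$. Thus all $\matF_p$-colorings extend over $S$, and $h_p(S)=2$. Theorem \ref{main:teo} gives $m_p(K)\geqslant\frac43$. Hence $m_p(K)\geqslant 2$, and $p$ divides $V_K'(-1)$.

Suppose now that $p=3$. Since $k,l\geqslant2$, there are two based $\matZ/9$-colorings that reduce to a basis of the based $\matF_3$-colorings. Their reductions extend over $S$, so $\theta(D)=0$ in $\matZ/9$ by Proposition \ref{three:prop}. By Corollary \ref{derivative:cor}, $9$ divides $V_K'(-1)$.
\end{proof}

\subsection{The sixth root of unity}
Let $A$ be a Seifert matrix of size $2g$ for a knot $K$, and set $G=A+A^T$. Let $\nu$ be the corank of $G$ modulo $3$, and $\delta$ the determinant of the non-degenerate form that $G$ induces on $\matF_3^{2g}/\ker G$. Lickorish and Millett \cite{LM} proved that $V_K(e^{i\pi/3})=\pm(i\sqrt3)^\nu$, and Lipson \cite{Lip} determined the sign; see also \cite{JL}. When $\nu$ is even the result reads
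\begin{equation} \label{Lipson:eqn}
V_K(e^{i\pi/3})=3^{\nu/2}\left(\frac{(-1)^{g-\nu/2}\,\delta}{3}\right)
\end{equation}
where the last factor is a Legendre symbol.

\begin{proof}[Proof of Theorem \ref{nine:teo}]
The hypothesis says that $\nu=2$ and that $(-1)^{g-1}\delta$ is not a square modulo $3$. Over the $3$-adic integers we can write
$$G\cong G_0\oplus\langle3^k\alpha\rangle\oplus\langle3^l\beta\rangle$$
where $G_0$ is unimodular, $\alpha$ and $\beta$ are units, and $k,l\geqslant1$. We have $\det G_0\equiv\delta \pmod 3$.

Since $K$ is slice, the value $(-1)^g\det G$ of its normalized Alexander polynomial at $-1$ is the square of an integer \cite{FM}. So $(-1)^{g-1}\delta\cdot(-\alpha\beta)$ is a square modulo $3$, and hence $-\alpha\beta$ is not. Up to a global sign, the $3$-primary part of the linking form of $\Sigma_K$ is $\langle\alpha^{-1}/3^k\rangle\oplus\langle\beta^{-1}/3^l\rangle$. Theorem \ref{linking:teo} applies.
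\end{proof}

\section{Examples} \label{examples:section}
We prove Theorems \ref{nine:example:teo} and \ref{sharp:teo}. We start from a ribbon knot whose colorings all extend, and we change its area weight without changing its Seifert matrix.

\subsection{Some ribbon knots} \label{pretzel:subsection}
Fix an odd prime $p$, and let $J$ be the pretzel knot $P(p,-p,2)$. For $p=3$ this is $8_{20}$, up to mirror image. The group $H_1(\Sigma_J)$ is presented by the Goeritz matrix $\left(\begin{smallmatrix}0&p\\p&2-p\end{smallmatrix}\right)$, so it is cyclic of order $p^2$.

Pick a crossing in the third column. Its oriented smoothing gives the two-component unlink, so $J$ is ribbon. Changing it gives the sum of the torus knot $T(2,p)$ and its mirror image. By the Conway skein relation, $J$ has the same Alexander polynomial as this sum, and that polynomial vanishes at $\omega$. So $\eta_\omega(J)\geqslant1$. Reducing modulo $p$ we get $\eta_\omega(J)\leqslant\dim H_1(\Sigma_J;\matF_p)=1$. A Seifert matrix has even size, so $\sigma_\omega(J)$ is odd, and Lemma \ref{signature:lemma} gives $|\sigma_\omega(J)|=1$.

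Let $J_n$ be the connected sum of $n$ copies of $J$. It is a ribbon knot with
$$H_1(\Sigma_{J_n})=(\matZ/p^2)^n,\qquad|\sigma_\omega(J_n)|=\eta_\omega(J_n)=n.$$
By Lemma \ref{signature:lemma}, all its $\matF_p$-colorings extend over any ribbon disc. Propositions \ref{cobordism:prop} and \ref{three:prop} then give the following.

\begin{lemma} \label{zero:lemma}
Let $D$ be a diagram of $J_n$. We have $\theta(D)=0$ for every coloring in $\matF_p^h$, and if $p=3$ also for every coloring in $(\matZ/9)^2$.
\end{lemma}

\subsection{Clasping two bundles}
A \emph{bundle of type} $(a,b)$ consists of four parallel vertical strands colored from left to right with
$$m,\quad m+a,\quad m+a+b,\quad m+b$$
for some $m\in U$. The product of the four reflections is the identity, so a strand that passes under the whole bundle keeps its color.

Take two adjacent bundles. Let the left one pass under the right one, and then let the new left one pass under the new right one. We call this tangle a \emph{clasp}. For $P,Q\in\Lambda^2U$ we write $\{P,Q\}=P\otimes Q+Q\otimes P$.

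\begin{lemma} \label{clasp:lemma}
In a clasp between bundles of types $(a,b)$ and $(c,d)$, the contributions of the $32$ crossings to the area weight sum to
\begin{equation} \label{clasp:eqn}
4\{a\wedge b,\,c\wedge d\}+2\{a\wedge c,\,b\wedge d\}-2\{a\wedge d,\,b\wedge c\}.
\end{equation}
\end{lemma}
\begin{proof}
Consider the first $16$ crossings. Let $x_1,\ldots,x_4$ and $y_1,\ldots,y_4$ be the colors of the two bundles at the bottom, and $r_i$ the color of the region on the left of $x_i$. Set $\rho_j=s_{y_{j-1}}\circ\cdots\circ s_{y_1}$. The crossing $(i,j)$ has a positive left corner and contributes $\theta(\rho_jr_i,\rho_jx_i,y_j)$. Define
$$\hat y_j=\rho_j^{-1}(y_j),\qquad o_j=\rho_j^{-1}(0),\qquad\alpha_i=x_i-r_i,\qquad\beta_j=\hat y_j-o_j.$$
The linear part of $\rho_j$ is $\pm1$, so the contribution equals
\begin{equation} \label{ij:eqn}
\big(\alpha_i\wedge(\hat y_j-x_i)\big)\otimes\big(\beta_j\wedge(\hat y_j-x_i)\big).
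\end{equation}

From $r_{i+1}=2x_i-r_i$ we get $\alpha_i+\alpha_{i+1}=x_{i+1}-x_i$, which equals $a,b,-a$ for $i=1,2,3$. It follows that
$$\sum_i\alpha_i=0,\qquad\sum_i\alpha_i\otimes x_i=b\otimes a-a\otimes b.$$
Similarly $o_{j+1}=2\hat y_j-o_j$ gives $\beta_j+\beta_{j+1}=\hat y_{j+1}-\hat y_j$. Since $\beta_j=(-1)^{j-1}y_j$, this equals $-c,d,c$ for $j=1,2,3$. It follows that
$$\sum_j\beta_j=0,\qquad\sum_j\beta_j\otimes\hat y_j=c\otimes d-d\otimes c.$$

Expand (\ref{ij:eqn}) and sum over $i$ and $j$. The terms that are quadratic in $x_i$ or in $\hat y_j$ sum to zero. We are left with
\begin{multline*}
-\sum_{i,j}(\alpha_i\wedge x_i)\otimes(\beta_j\wedge\hat y_j)-\sum_{i,j}(\alpha_i\wedge\hat y_j)\otimes(\beta_j\wedge x_i)\\
=4\,(a\wedge b)\otimes(c\wedge d)+\{a\wedge c,\,b\wedge d\}-\{a\wedge d,\,b\wedge c\}.
\end{multline*}
The other $16$ crossings give the same expression with $(a,b)$ and $(c,d)$ exchanged. The total is (\ref{clasp:eqn}).
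\end{proof}

\subsection{Modifying a Seifert surface}
The move we describe is an instance of clasper surgery \cite{Ha}. Draw a Seifert surface for $J$ as a disc with bands that lie flat in the plane of the diagram, except where they cross. Let $F$ be the boundary sum of $n$ copies of it, so that $\partial F=J_n$. Given a coloring, the difference between the colors of the two sides of a band is constant along the band, up to sign. We call it the \emph{jump} of the band.

Choose four bands $B_1,\ldots,B_4$, not necessarily distinct. By an isotopy, pull a finger out of each band. Let the four fingers cross a box vertically, in the order $B_2,B_1,B_3,B_4$, with their tips just above the box. The box now contains eight vertical pieces of band, the \emph{legs}, which we number from left to right. We replace them with flat bands that follow the pure braid
$$(\sigma_2^2\sigma_6^2)\cdot(\sigma_4\sigma_3\sigma_5\sigma_4)^{-2}\cdot(\sigma_2^2\sigma_6^2)^{-1}.$$
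The middle factor clasps the pair of legs $3,4$ with the pair $5,6$. Let $F'$ be the new surface and $K=\partial F'$.

\begin{lemma} \label{modification:lemma}
The surfaces $F$ and $F'$ have the same Seifert matrix. The colorings of $J_n$ and of $K$ are in bijection, and corresponding colorings agree outside the box. If $B_j$ has jump $u_j$, the area weight of $K$ is that of $J_n$ plus the expression (\ref{clasp:eqn}), where
$$a=\pm u_1,\qquad b=\pm2u_2,\qquad c=\pm u_3,\qquad d=\pm2u_4.$$
\end{lemma}
\begin{proof}
The first and last factors of the braid change linking numbers by opposite amounts. The clasp does not change them, because a curve on $F$ runs through the two legs of a finger in opposite directions. So the Seifert matrix is unchanged.

Fix a coloring of $J_n$. At the bottom of the box, the sides of the legs $3,4$ have colors $x,x+a,x+a,x$ with $a=\pm u_1$. In $\sigma_2^2$ the third leg passes once under the second, so its two colors are translated by $\pm2u_2$. The legs $3,4$ then form a bundle of type $(a,b)$. In the same way the legs $5,6$ form a bundle of type $(c,d)$. The colors above the clasp are the same as those below it, and the last factor restores the original ones. We get a coloring of $K$. Every coloring arises in this way, since the Seifert matrix determines their number.

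The first and last factors are colored mirror images of each other, so their contributions cancel. We conclude by Lemma \ref{clasp:lemma}.
\end{proof}

Let $R=\matF_p$, or $R=\matZ/9$ if $p=3$. For $j=1,\ldots,n$, pick an $R$-coloring $x^j$ of $J_n$ that is non-constant modulo $p$ on the $j^{\rm th}$ summand and is constant on the others. These reduce to a basis of the $\matF_p$-colorings modulo the constant ones. Together they give a coloring in $U=R^n$.

A coloring whose jumps are all zero is constant. So the $j^{\rm th}$ summand contains a band $C_j$ on which the jump of $x^j$ is a unit. For the $U$-coloring, the jumps of $C_1,\ldots,C_n$ form a basis of $U$.

To apply the results of Section \ref{estimates:section} to $K$, we transform its diagram into a closed braid by Reidemeister moves. Adding a constant to the $U$-coloring at the start, we may suppose that it becomes based. This does not affect the jumps, nor Lemma \ref{zero:lemma}.

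\subsection{The two constructions}
We only have to choose the bands.

\begin{proof}[Proof of Theorem \ref{nine:example:teo}]
Take $p=3$, $n=2$ and $R=\matZ/9$, with $B_1=B_3=C_1$ and $B_2=B_4=C_2$. Then $a,b$ form a basis of $U$, while $c=\pm a$ and $d=\pm b$. Lemmas \ref{zero:lemma} and \ref{modification:lemma} show that the area weight of $K$ is
$$\pm12\,(a\wedge b)\otimes(a\wedge b),$$
which is not zero in $\matZ/9$. By Corollary \ref{derivative:cor}, $V_K'(-1)$ is not divisible by $9$. The knots $K$ and $J_2$ share a Seifert matrix, so (\ref{Lipson:eqn}) gives
\[V_K(e^{i\pi/3})=V_J(e^{i\pi/3})^2=(\pm i\sqrt3)^2=-3. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp:teo}]
Take $n=4$ and $R=\matF_p$, with $B_j=C_j$ for all $j$. The knot $K$ has the Seifert matrix of $J_4$, so $|\sigma_\omega(K)|=\eta_\omega(K)=4$. Its area weight is (\ref{clasp:eqn}), where now $a,b,c,d$ form a basis of $U$.

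We compute $\Theta$ in this basis; a change of basis only multiplies it by a unit. The expression (\ref{clasp:eqn}) has six monomials. A product of two of them is non-zero only when they belong to the same bracket $\{P,Q\}$. In that case it is a multiple of
$$(P\wedge Q)\otimes(P\wedge Q)=(a\wedge b\wedge c\wedge d)\otimes(a\wedge b\wedge c\wedge d).$$
Therefore $\Theta=4^2+2^2+(-2)^2=24$. This is not zero since $p\geqslant5$, and Proposition \ref{leading:prop} gives $m_p(K)=2$.

We now bound the ribbon genus from above. If we remove the band $B_4$ from $F'$, the legs $7,8$ disappear. The finger of $B_3$ can then be withdrawn from the clasp, and $\sigma_2^2$ cancels with $\sigma_2^{-2}$. So $F'\setminus B_4$ and $F\setminus B_4$ are isotopic, and $K$ is obtained from $J_4$ by two oriented saddle moves. Adding these saddles to a ribbon disc for $J_4$, we get a ribbon surface of genus one for $K$.

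Finally, take the connected sum of $g$ copies of $K$. It has the Seifert matrix of $J_{4g}$ and ribbon genus at most $g$. The invariants $\sigma_\omega$, $\eta_\omega$ and $m_p$ are additive, so they take the stated values. Theorem \ref{genus:teo} gives $2g_r\geqslant4g+4g-6g=2g$.
\end{proof}

\section{Open questions} \label{questions:section}
Two problems are left open by our arguments.

\subsection{Slice knots}
Let $S$ be an arbitrary slice disc. A character $H_1(\Sigma_K)\to\matF_p\subset\matQ/\matZ$ that vanishes on the subgroup $P$ still extends to $H_1(W)$. However the extension may have order larger than $p$, and Theorem \ref{main:teo} says nothing about such characters.

\begin{quest}
Does Theorem \ref{nine:teo} hold for all slice knots? Does Theorem \ref{genus:teo} hold for the slice genus?
\end{quest}

A slice knot with $V_K(e^{i\pi/3})=-3$ and $V_K'(-1)\not\equiv0\pmod 9$ would be a counterexample to the slice-ribbon conjecture, certified by its Jones polynomial.

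\subsection{Higher terms}
We have used only the quartic part of $\Phi$ on the special variables, and only to first order in $t+1$. By Theorem \ref{sharp:teo} the constant $\frac23$ cannot be improved for $p\geqslant 5$. The later coefficients may still obey finer congruences.

\begin{quest}
Do the Taylor coefficients at $t=-1$ of the Jones polynomial of a ribbon knot satisfy further congruences that fail for some algebraically slice knot?
\end{quest}

\end{document}
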